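\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Inf}{Inf}
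\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adv}{adv}
\title{Tight Bounds for Truthful Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how well an efficient truthful-in-expectation mechanism can
approximate Max-Cut when the edge weights are reported by selfish agents.
The optimal ratio is a constant $\alpha^*$, defined by a variational problem
in Gaussian space, with $0.762<\alpha^*\le\frac12+\frac1\pi<0.819$. It lies
strictly between the ratio $1/2$ of a random cut and the Goemans--Williamson
ratio $0.878$. We attain every ratio below $\alpha^*$ with an exactly truthful
mechanism, which can also be made differentially private. We also prove, using
the Unique Games Theorem, that no efficient truthful mechanism exceeds
$\alpha^*$ unless $\NP=\RP$. The mechanism optimizes a convex Gaussian rounding
over a regularized semidefinite relaxation. The lower bound shows that every
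efficient truthful mechanism gives rise to a convex rounding that is at least
as good. Finally, we classify the Boolean predicates, applied to literals, for
which a truthful mechanism can beat the random assignment. Max-2SAT and
Max-2LIN are not among them.
\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that a set of items must be split into two groups, and that each of
several agents cares about keeping certain pairs apart. Only the agents know
their preferences, so they must be given an incentive to report them. The VCG
mechanism provides one, but it has to find an optimal split, and substituting
an approximation algorithm generally destroys the incentive. Whether efficient
truthful mechanisms can match efficient algorithms is the basic question of
algorithmic mechanism design~\cite{NR01,DRY11}. We answer it for Max-Cut, the
standard example of approximation by semidefinite programming.

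Formally, an outcome is a cut $x\in\{\pm1\}^n$. Agent $i$ holds nonnegative
integer edge weights $w^i$ and has value
$w^i(x)=\sum_{u<v}w^i_{uv}(1-x_ux_v)/2$. The welfare is $w(x)$, where
$w=\sum_iw^i$, and $\OPT(w)$ is its maximum. A mechanism maps reported weights
to a random cut and random payments. It is \emph{truthful} (in expectation) if,
whatever the others report, every agent maximizes her expected value minus her
expected payment by reporting her own weights. It is \emph{efficient} if its
expected running time is polynomial in $n$ and the length of the reports. It
has \emph{ratio} $\alpha$ if, on all reports,
\begin{equation}\label{eq:ratio}
 \E\,w(x)\ge\alpha\OPT(w).
\end{equation}

Table~\ref{tab:prior} shows what is known. Without incentives, the ratio
$\alpha_{\mathrm{GW}}\approx0.878$ of Goemans and Williamson~\cite{GW95} is
optimal~\cite{KKMO07,MOO10} under Khot's Unique Games Conjecture~\cite{Kho02},
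whose proof was released this year~\cite{OAI26}. With incentives, there are two
general methods. Lavi and Swamy~\cite{LS11} turn linear programming relaxations
of packing problems into truthful mechanisms. Dughmi, Roughgarden, and
Yan~\cite{DRY11} introduced convex rounding and obtained the optimal ratio
$1-1/e$ for auctions with matroid rank sum valuations, and Dughmi~\cite{Dug11}
did the same for public projects. Neither method has, to our knowledge, improved
on a uniformly random cut.

On the negative side, truthfulness is known to be costly for general submodular
valuations. This was shown for deterministic mechanisms in~\cite{PSS08,Dob11},
and for randomized ones by Dughmi and Vondr\'ak~\cite{DuV11} in the value oracle
model. Dobzinski and Vondr\'ak~\cite{DoV12} gave computational separations, both
for specially constructed succinct valuations and for coverage valuations under
an exact cardinality constraint. These results do not cover cut valuations. For
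Max-Cut, every ratio between $1/2$ and $\alpha_{\mathrm{GW}}$ remained possible.
We show that the answer is neither endpoint, and we identify it.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Result & Incentives & Running time & Ratio\\
\midrule
VCG & truthful & exponential & $1$\\
\cite{GW95} & none & polynomial & $\alpha_{\mathrm{GW}}\approx0.878$\\
Random cut & truthful & polynomial & $1/2$\\
Theorem~\ref{thm:main} & truthful & polynomial & $\alpha^*-\eta$, where $\alpha^*>0.762$\\
\midrule
Lower bound~\cite{KKMO07,MOO10} & none & polynomial & at most $\alpha_{\mathrm{GW}}$\\
Theorem~\ref{thm:lower} & truthful & polynomial & at most $\alpha^*$, where $\alpha^*<0.819$\\
\bottomrule
\end{tabular}
\caption{Approximation ratios for Max-Cut with reported weights. Here $\eta>0$
is any constant, and running times are in expectation. The last two rows use the
Unique Games Theorem and assume $\NP\ne\RP$.}
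\label{tab:prior}
\end{table}

\subsection{Our results}

For a measurable function $\phi:\R^M\to[-1,1]$, let
$S_\phi(\rho)=\E[\phi(g)\phi(g')]$, where $g,g'$ are standard Gaussian vectors
with $\E[g'g^\top]=\rho I$. Let $\cG$ consist of the pointwise limits on
$(-1,1)$ of finite convex combinations of such functions, over all $M$. We call
the members of $\cG$ \emph{rounding curves} and define
\begin{equation}\label{eq:alpha}
 \alpha^*\coloneqq\sup\Bigl\{\frac{1-f(\rho)}2:
 f\in\cG\text{ is convex},\ -1<\rho<1\Bigr\}.
\end{equation}

\begin{theorem}[Truthful Max-Cut]\label{thm:main}
For every $\eta>0$ there is an efficient truthful mechanism with ratio
$\alpha^*-\eta$. Its payments are nonnegative, and truthful agents have
nonnegative expected utility. For $\eps,\delta\in(0,1/2]$, there is also an
efficient truthful mechanism for rational weights whose output cut is
$(\eps,\delta)$-differentially private and satisfies
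\[
 \E\,w(x)\ge(\alpha^*-\eta)\OPT(w)-O\bigl(n\log(1/\delta)/\eps\bigr).
\]
The hidden constant depends on $\eta$ alone.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Unless $\NP=\RP$, no efficient truthful mechanism for Max-Cut has a constant
ratio greater than $\alpha^*$, even when there is a single agent.
\end{theorem}

\begin{proposition}[The constant]\label{prop:constant}
We have
$0.762<\frac12+\frac1\pi\arcsin\frac{11}{15}\le\alpha^*\le\frac12+\frac1\pi<0.819$.
\end{proposition}

The two theorems match. We do not know a closed form for $\alpha^*$, and
Proposition~\ref{prop:constant} is all that we prove about its numerical value.

The picture changes when variables may be negated. Fix a nonconstant predicate
$P:\{\pm1\}^q\to\{0,1\}$. In Max-$P$, the agents put nonnegative integer weights
on constraints $P(b_1x_{u_1},\dots,b_qx_{u_q})$, with distinct variables and
signs $b_i\in\{\pm1\}$. An agent's value is the weight of her satisfied
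constraints. A random assignment is truthful and has ratio $\mu=\E P$. Let
$P^{=1}(y)=\sum_i\widehat P(\{i\})y_i$ be the linear part of $P$.
Following~\cite{CHIS12}, call $P$ \emph{Chow-robust} if $P^{=1}$ is positive
on $P^{-1}(1)$ and negative on $P^{-1}(0)$. Majority of an odd number of bits
is an example.

\begin{theorem}[Boolean predicates]\label{thm:dichotomy}
If $P$ is Chow-robust, then Max-$P$ has an efficient truthful mechanism with a
constant ratio greater than $\mu$. Otherwise it has none, unless $\NP=\RP$.
\end{theorem}

Thus the optimal truthful ratio is $1/2$ for Max-2LIN and $3/4$ for Max-2SAT
with two literals per clause. Without incentives, these problems admit the
ratios $0.878$ and $0.940$~\cite{GW95,LLZ02}.

\subsection{Technical overview}

\paragraph{Making the rounding convex.}
A Gaussian rounding turns a correlation matrix $X$ into a random cut with
$\E[x_ux_v]=f(X_{uv})$. If we choose $X$ to maximize the expected welfare
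\emph{after} rounding, VCG payments make the mechanism truthful~\cite{DRY11}.
This is a concave maximization problem when $f$ is convex. Hyperplane rounding
has $f=\frac2\pi\arcsin$, which is concave on $[-1,0]$, and by symmetry no
nonlinear odd function is convex. We therefore add even powers of $\rho$. They
supply the missing curvature but raise $f(-1)$, and $\alpha^*$ records the best
trade-off.

\paragraph{A log-determinant term.}
Exact truthfulness requires sampling from the rounding of an exact optimizer.
We add $\lambda\log\det X$ to the objective. This term does not depend on the
reports, so it does not affect incentives, and it makes the optimizer unique
and well conditioned. For larger $\lambda$, it also makes Gaussian samples from
the optimizer differentially private.

\paragraph{The range of a mechanism reproduces itself.}
A truthful agent with large weights must receive almost the best distribution
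that any smaller report could obtain. Assign labels to the vertices, and call a
curve $f$ \emph{available} if, for every labeling, some mixture of reports makes
each pair at most $f(\rho)$-correlated, where $\rho$ is the correlation of its
labels. Bipartite reports show that a certain line $\ell$ is available.

Now submit a Unique Games reduction in which each label has $k$ bits. On a
satisfiable instance, the mechanism must do as well as the curve $B_kf$, where
$B_k$ is the Bernstein operator. An efficient mechanism must then do as well on
some unsatisfiable instance, where its output is described by a rounding curve.
The key point is that this new curve is itself available, on a polynomially
smaller vertex set, because the output belongs to the range of the mechanism.
The argument can therefore be repeated.

\paragraph{Bernstein operators force convexity.}
Repetition leads to a rounding curve that approximately satisfies $f\le\ell$ and
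$f\le B_kf$. Since $B_kf-f\approx(1-\rho^2)f''/(2k)$, such a curve is convex in
the limit, and so the ratio is at most $\alpha^*$. We carry this out in the
contrapositive. A separating hyperplane gives a single test, and a potential
argument finds a level at which that test decides Unique Games.

\subsection{Comparison with earlier techniques}

The mechanism is an instance of the convex rounding framework of~\cite{DRY11},
from which we also take the idea of exact sampling by progressively more
accurate optimization. Rounding by general functions of Gaussian projections
goes back to Feige and Langberg~\cite{FL06}, and applying a power series to the
Gram matrix goes back to Krivine~\cite{Kri77}. Gaussian samples from a
log-determinant regularized program were used for private graph release
in~\cite{EKKL20,EKK26,LM26}. We adapt their stability argument to a nonlinear
objective and use a R\'enyi bound of Liu and Meng~\cite{LM26}. Huang and
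Kannan~\cite{HK12} obtained privacy and truthfulness together with an entropy
regularizer, but their mechanism is inefficient for NP-hard problems.

The lower bound builds on the long code reduction of~\cite{KKMO07} and the
invariance principle of~\cite{MOO10}. These tools show that Gaussian rounding is
optimal among algorithms~\cite{OW08,Rag08}. The use of large reports to remove
payments, and of truthfulness at several successive scales, appears
in~\cite{DuV11,DoV12}. What we add is the extraction of a new available curve
from the output of the reduction, and the use of Bernstein operators to force
convexity.

\paragraph{Organization.}
After the preliminaries, Section~\ref{sec:mechanism} defines the mechanism and
Section~\ref{sec:analysis} proves Proposition~\ref{prop:constant} and
Theorem~\ref{thm:main}. Sections~\ref{sec:lower} and~\ref{sec:predicates} prove
Theorems~\ref{thm:lower} and~\ref{thm:dichotomy}. Exact sampling is deferred to
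Appendix~\ref{sec:implementation}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Rounding curves.}
Let $\mathcal P$ be the set of power series $\sum_ja_j\rho^j$ with $a_j\ge0$ and
$\sum_ja_j\le1$. Their derivatives of each fixed order are uniformly bounded on
compact subintervals of $(-1,1)$. On $\mathcal P$, coefficientwise convergence
is equivalent to pointwise convergence on $(-1,1)$, and to locally uniform
convergence of all derivatives. The set $\mathcal P$ is compact in this
topology. The Hermite expansion gives $S_\phi(\rho)=\sum_jW_j(\phi)\rho^j$,
where $W_j(\phi)$ is the squared norm of the degree-$j$ part of $\phi$. Hence
$\cG$ is a compact convex subset of $\mathcal P$.

\paragraph{Truthfulness.}
Consider one agent who reports integer weights on $K$ possible constraints. Let
$y(w)\in[0,1]^K$ list the probabilities that the constraints are satisfied on
report $w$. Our lower bounds use truthfulness only through the next lemma.

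\begin{lemma}[Large reports]\label{lem:range}
Let $D$ be a probability vector on the constraints, let $t\ge1$, and put
$\widehat D=\lfloor tD\rfloor$ coordinatewise. For a truthful mechanism and
every report $w$,
\[
 \ip{D}{y(\widehat D)}\ge\ip{D}{y(w)}-(\norm w_1+K)/t.
\]
\end{lemma}
\begin{proof}
Add the incentive constraints that compare $\widehat D$ with $w$ and $w$ with
$\widehat D$. The payments cancel, leaving
$\ip{\widehat D-w}{y(\widehat D)-y(w)}\ge0$. Hence
$\ip{\widehat D}{y(\widehat D)-y(w)}\ge-\norm w_1$. Finally,
$\norm{tD-\widehat D}_1\le K$.
\end{proof}

\paragraph{Boolean functions.}
For $\psi:\{\pm1\}^M\to[-1,1]$, put
$\Stab_r(\psi)=\sum_Sr^{|S|}\widehat\psi(S)^2$. This is $\E[\psi(z)\psi(z')]$
for an \emph{$r$-correlated pair}, in which the pairs $(z_l,z'_l)$ are
independent, have uniform marginals, and satisfy $\E z_lz'_l=r$. The influences
$\Inf_l^{\le d}(\psi)=\sum_{S\ni l,\,|S|\le d}\widehat\psi(S)^2$ are convex in
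$\psi$, are at most one, and sum to at most $d$.

We use two standard facts; see~\cite[Chapter~11]{OD14}. The first is the
invariance principle~\cite{MOO10}. If $Q$ is multilinear of degree at most $d$,
with variance at most one and influences at most $\tau$, and $\Psi$ is
$1$-Lipschitz, then the means of $\Psi(Q)$ under uniform signs and under
standard Gaussians differ by at most $C_d\tau^{1/4}$. The second is Gaussian
hypercontractivity: the Ornstein--Uhlenbeck operator satisfies
$\norm{U_\theta h}_2\le\norm h_{1+\theta^2}$.

\begin{lemma}[Gaussian approximation]\label{lem:invariance}
For $\theta\in(0,1)$ and $\epsilon>0$ there are $d$ and $\tau>0$ with the
following property. If $\psi:\{\pm1\}^M\to[-1,1]$ has
$\Inf_l^{\le d}(\psi)\le\tau$ for all $l$, then some $\phi:\R^M\to[-1,1]$
satisfies $|\Stab_r(\psi)-S_\phi(r)|\le\epsilon$ for all $|r|\le\theta$.
\end{lemma}
\begin{proof}
For $\beta\in(0,1)$, let $Q(z)=\sum_{|S|\le d}\beta^{|S|}\widehat\psi(S)z^S$,
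where $z^S=\prod_{l\in S}z_l$, and define $S_Q$ in the same way as $S_\phi$.
Comparing coefficients gives, for $|r|\le\theta$,
\[
 |\Stab_r(\psi)-S_Q(r)|\le\frac{2(1-\beta)}{1-\theta}+\theta^d.
\]
On the cube, $Q$ is within $\beta^d$ in $L^2$ of the untruncated sum, which is an
average of values of $\psi$ and so lies in $[-1,1]$. Let $\phi$ be $Q$ clipped to
$[-1,1]$ on Gaussian space, and put $h=Q-\phi$. The invariance principle, with
$\Psi$ the distance to $[-1,1]$, gives $\norm h_1\le\beta^d+C_d\tau^{1/4}$. Also
$\norm h_2\le\norm Q_2\le1$. Hypercontractivity and H\"older's inequality now give
\[
 |S_Q(r)-S_\phi(r)|=|\ip{U_rh}{Q+\phi}|
 \le2\norm h_{1+\theta^2}\le2\norm h_1^{(1-\theta^2)/(1+\theta^2)}.
\]
Choose $\beta$ close to one, then $d$ large, and then $\tau$ small.
\end{proof}

\paragraph{Hard problems.}
A unique game is a bipartite multigraph on $V\cup U$ in which each edge
$e=(v,u)$ carries a permutation $\pi_e$ of $[R]$. A labeling $L$ satisfies $e$
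if $L(u)=\pi_e(L(v))$. The value is the largest fraction of edges that a
labeling satisfies.

\begin{theorem}[Unique Games Theorem~\cite{OAI26}]\label{thm:ug}
For every $\zeta>0$ there are $R$ and a polynomial-time reduction that maps
satisfiable 3SAT formulas to unique games on $[R]$ of value at least $1-\zeta$,
and unsatisfiable ones to games of value at most $\zeta$.
\end{theorem}

This result is at present a preprint. Theorem~\ref{thm:lower} and the negative
half of Theorem~\ref{thm:dichotomy} depend on it. Our mechanisms do not.

\paragraph{Privacy.}
A random cut is $(\eps,\delta)$-differentially private if, for any two report
profiles whose totals satisfy $\norm{w-w'}_1\le1$, every event has probabilities
$p,p'$ with $p\le e^\eps p'+\delta$. The R\'enyi divergence $D_a$ of order $a>1$
adds over independent samples and does not increase under postprocessing. A
bound $D_a\le b$ for all such pairs of profiles implies
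$(b+\log(1/\delta)/(a-1),\delta)$-privacy~\cite{Mir17}.

\section{The mechanism}\label{sec:mechanism}

We first replace a nearly optimal curve in~\eqref{eq:alpha} by a rounding with a
finite description. A \emph{step function} is a function $\R^M\to[-1,1]$ that
takes a constant rational value on each cell of a finite grid with rational
breakpoints. Fix a rational $\eta\in(0,1/10)$.

\begin{lemma}[A finite rounding]\label{lem:finite}
There are step functions $\phi_1,\dots,\phi_m$ on a common space $\R^M$, rational
probabilities $p_1,\dots,p_m$, and a rational $\theta\in(0,1)$ such that
\begin{equation}\label{eq:curve}
 f(\rho)\coloneqq\sum_lp_lS_{\phi_l}(\theta\rho)
\end{equation}
is convex on $[-1,1]$ and satisfies $(1-f(-1))/2\ge\alpha^*-3\eta$.
\end{lemma}
\begin{proof}
Choose a convex $f_0\in\cG$ and a rational $\rho_0$ with
$(1-f_0(\rho_0))/2>\alpha^*-\eta$. By Proposition~\ref{prop:constant}, whose
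proof is independent of this lemma, $f_0(\rho_0)<0$. Hence $\rho_0=-\theta$ with
$\theta\in(0,1)$. The function $\sgn(g_1g_2)$ has curve
$f_1(\rho)=(\frac2\pi\arcsin\rho)^2$. This is an even series with nonnegative
coefficients, so $f_1''\ge f_1''(0)=8/\pi^2$. Thus $f_2=(1-\eta)f_0+\eta f_1$ lies
in $\cG$, has $f_2''\ge8\eta/\pi^2$, and satisfies
$(1-f_2(-\theta))/2>\alpha^*-2\eta$.

Every $\phi$ is an $L^2$ limit of step functions, and
$|S_\phi-S_{\phi'}|\le2\norm{\phi-\phi'}_2$. Rational mixtures of curves of step
functions therefore converge to $f_2$, together with their second derivatives,
uniformly on $[-\theta,\theta]$. A close enough mixture has both properties.
\end{proof}

Fix such a rounding, and let $L_f=\max_{[-1,1]}|f'|$. These objects depend only
on $\eta$. For a public rational $\lambda>0$ and a positive definite matrix $X$
with unit diagonal, define
\begin{equation}\label{eq:objective}
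 F_w(X)\coloneqq\sum_{u<v}w_{uv}\frac{1-f(X_{uv})}2,\qquad
 \Phi_w(X)\coloneqq F_w(X)+\lambda\log\det X.
\end{equation}
Since $f$ is convex and $w\ge0$, the function $\Phi_w$ is strictly concave. It
tends to $-\infty$ at singular matrices, so it has a unique maximizer $X(w)$.
Write $w^{-i}=w-w^i$.

\begin{algorithm}[ht]
\caption{\textsc{TruthfulCut}$(w^1,w^2,\dots)$}\label{alg:main}
\begin{algorithmic}[1]
\State $X\gets X(w)$, where $w=\sum_iw^i$
\State Draw $l$ with probability $p_l$
\State Draw $z^1,\dots,z^M$ independently from $N(0,\theta X+(1-\theta)I)$
\State For each vertex $u$ independently, draw $x_u\in\{\pm1\}$ with mean
 $\phi_l(z^1_u,\dots,z^M_u)$
\State Charge agent $i$ the expected amount
 $\mathrm{pay}_i=\max\Phi_{w^{-i}}-\Phi_{w^{-i}}(X)$
\State \Return $x$
\end{algorithmic}
\end{algorithm}

For $u\ne v$, the vectors $(z^j_u)_j$ and $(z^j_v)_j$ in
Algorithm~\ref{alg:main} are standard Gaussians with correlation $\theta X_{uv}$.
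Hence $\E[x_ux_v]=f(X_{uv})$, and every weight vector $w'$ has expected value
\begin{equation}\label{eq:value}
 \E\,w'(x)=F_{w'}(X).
\end{equation}

\section{Analysis}\label{sec:analysis}

\subsection{The constant}

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
For any $\phi$, we have $W_1(\phi)=|\E[\phi(g)g]|^2\le(\E|g_1|)^2=2/\pi$. Every
$f\in\cG$ therefore has $f(0)\ge0$ and $0\le f'(0)\le2/\pi$. If $f$ is convex,
then $f(\rho)\ge f(0)+\rho f'(0)\ge-2/\pi$. This proves $\alpha^*\le1/2+1/\pi$.

For the other direction, put
\[
 h(\rho)=\frac{13\rho+\rho^2+\rho^4}{15},\qquad
 f(\rho)=\frac2\pi\arcsin h(\rho).
\]
For $j\in\{1,2,4\}$, let $Y_j$ be $m^{-1/2}$ times a sum of $m$ products of $j$
standard Gaussians, using distinct coordinates throughout. Let
$Y=(\sqrt{13}\,Y_1+Y_2+Y_4)/\sqrt{15}$. On $\rho$-correlated inputs, the two
values of $Y$ converge in law, as $m\to\infty$, to standard Gaussians with
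correlation $h(\rho)$. Sheppard's formula gives $S_{\sgn Y}(\rho)\to f(\rho)$, so
$f\in\cG$.

The curve $f$ is convex on $[0,1)$ because its coefficients are nonnegative. On
the negative side, put $p=13/15$ and $G(r)=-h(-r)=(13r-r^2-r^4)/15$. On $[0,1]$
we have $G'>0$ and $0\le G\le pr$. It suffices to show that $\arcsin G$ is
concave, or equivalently that $H=(G')^2/(1-G^2)$ is decreasing. Now $H(0)=p^2$
and
\[
 H'=\frac{2G'\,(G''+GH)}{1-G^2}.
\]
At any point where $H\le p^2$,
\[
 15(G''+GH)\le-(2+12r^2)+\frac{2197}{225}\,r<0,
\]
because $(2197/225)^2<96$. So $H$ never rises above $p^2$ and is decreasing on
$[0,1]$. Thus $f$ is convex, and $f(\rho)\to-\frac2\pi\arcsin\frac{11}{15}$ as
$\rho\to-1$.
\end{proof}

\subsection{Truthfulness and welfare}

\begin{lemma}[Incentives]\label{lem:truthful}
Algorithm~\ref{alg:main} is truthful. Its expected payments satisfy
$0\le\mathrm{pay}_i\le F_{w^i}(X(w))\le\norm{w^i}_1$.
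\end{lemma}
\begin{proof}
If agent $i$ has weights $w'$ and reports $w^i$, then by~\eqref{eq:value} her
expected utility is $\Phi_{w'+w^{-i}}(X(w))-\max\Phi_{w^{-i}}$. The second term
does not depend on her report, and the report $w'$ maximizes the first. The
payment is nonnegative by definition. Since $\Phi_w\ge\Phi_{w^{-i}}$ pointwise,
we have $F_{w^i}(X(w))-\mathrm{pay}_i=\max\Phi_w-\max\Phi_{w^{-i}}\ge0$.
\end{proof}

\begin{lemma}[Welfare]\label{lem:welfare}
The output satisfies
$\E\,w(x)\ge(\alpha^*-4\eta)\OPT(w)-\lambda n\log(1/\eta)$.
\end{lemma}
\begin{proof}
Let $x^*$ be an optimal cut, and put $X^\circ=(1-\eta)x^*(x^*)^\top+\eta I$. Then
$\log\det X^\circ\ge n\log\eta$. An edge cut by $x^*$ has
$X^\circ_{uv}=-1+\eta$, and convexity gives $f(-1+\eta)\le f(-1)+2\eta$. The
other edges contribute nonnegatively, so
$F_w(X^\circ)\ge(\alpha^*-4\eta)\OPT(w)$. Hadamard's inequality gives
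$\log\det X(w)\le0$, and therefore
$F_w(X(w))\ge\Phi_w(X(w))\ge\Phi_w(X^\circ)$.
\end{proof}

\subsection{Privacy}

We use the following bound from~\cite[proof of Lemma~4.3]{LM26}. There are
absolute constants $c,C>0$ such that, if $X_0,X_1\succ0$ satisfy
$\norm{X_0^{-1/2}(X_1-X_0)X_1^{-1/2}}_F\le\chi$, and if $a>1$ and $a\chi\le c$,
then
\begin{equation}\label{eq:renyi}
 D_a\bigl(N(0,X_0)\Vert N(0,X_1)\bigr)\le Ca\chi^2.
\end{equation}

\begin{lemma}[Stability]\label{lem:stable}
If $\norm{w-w'}_1\le1$, then $X_0=X(w)$ and $X_1=X(w')$ satisfy the Frobenius
bound above with $\chi=L_f/(2\lambda)$.
\end{lemma}
\begin{proof}
Put $\Delta=X_1-X_0$ and $Z=X_0^{-1/2}\Delta X_1^{-1/2}$, and let $\partial$
denote the derivative in direction $\Delta$. Both optimizers are positive
definite and $\Delta$ has zero diagonal, so
$\partial\Phi_w(X_0)=\partial\Phi_{w'}(X_1)=0$. Concavity gives
$\partial F_w(X_1)\le\partial F_w(X_0)$. Hence
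\begin{align*}
 \lambda\norm Z_F^2=\lambda\tr\bigl((X_0^{-1}-X_1^{-1})\Delta\bigr)
 &=\partial F_{w'}(X_1)-\partial F_w(X_0)\\
 &\le\partial F_{w'}(X_1)-\partial F_w(X_1)
 \le\frac{L_f}2\max_{u,v}|\Delta_{uv}|.
\end{align*}
The rows of $X_0^{1/2}$ and $X_1^{1/2}$ are unit vectors, so
$|\Delta_{uv}|\le\norm Z_F$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:truthful} gives the statements about incentives, and
Appendix~\ref{sec:implementation} gives efficiency. For integer weights, take
$\lambda=\eta^2/n$. The additive loss in Lemma~\ref{lem:welfare} is then at most
$\eta$, and $\OPT(w)\ge1$ unless $w=0$. So the ratio is at least $\alpha^*-5\eta$.

For privacy, the cut is a postprocessing of $M$ independent samples from
$N(0,X(w))$. Take $a=1+2\log(1/\delta)/\eps$, and let $\lambda$ be a sufficiently
large multiple of $\log(1/\delta)/\eps$, depending on $M$ and $L_f$. Then
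$a\chi\le c$ and $MCa\chi^2\le\eps/2$. Lemma~\ref{lem:stable}
and~\eqref{eq:renyi} give $(\eps,\delta)$-privacy, and Lemma~\ref{lem:welfare}
gives the welfare bound. Rescaling $\eta$ completes the proof.
\end{proof}

\section{Lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower}. Fix an efficient truthful mechanism for one
agent with ratio $\alpha$, where $\alpha^*<\alpha\le1$, and put
\[
 \ell(\rho)\coloneqq1-\alpha(1-\rho).
\]
We relabel the vertices by a uniformly random permutation before running the
mechanism, and undo the relabeling afterwards. This preserves truthfulness,
efficiency, and the ratio, and makes the mechanism equivariant under
permutations.

\subsection{A separating weight}

For an integer $k\ge2$, put $\Gamma=\{-1+2i/k:0\le i\le k\}$, $\gamma=k^{-2}$,
and $\theta=1-k^{-4}$. Let $\xi_r\in\Gamma$ be the average of $k$ independent
signs with mean $r$. For $f:\Gamma\to\R$ and $\rho\in\Gamma$, define a damped
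Bernstein operator by
\begin{equation}\label{eq:T}
 Tf(\rho)\coloneqq\E\bigl[(1-\gamma)f(\xi_{\theta\rho})
 +\gamma\ell(\xi_{\theta\rho})\bigr].
\end{equation}
The map $T$ is affine, monotone, and $1$-Lipschitz in the supremum norm. Let
$\cG_\theta$ be the compact convex set of functions $\rho\mapsto h(\theta\rho)$
on $\Gamma$ with $h\in\cG$. For a distribution $\nu$ on $\Gamma$, write
$\nu(f)=\sum_\rho\nu(\rho)f(\rho)$.

\begin{lemma}[Separation]\label{lem:separation}
There are $k\ge2$, a rational distribution $\nu$ on $\Gamma$, and a rational
$\kappa\in(0,1)$ such that $\nu(f)\ge\nu(Tf)+\kappa$ for all $f\in\cG_\theta$.
\end{lemma}
\begin{proof}
Suppose that for some $k$ no $f\in\cG_\theta$ satisfies $f\le Tf$ on $\Gamma$. By
compactness, $\min_f\max_\rho(f-Tf)(\rho)>0$. The minimax theorem then gives
$\nu$, which we may perturb to be rational.

Otherwise, for each $k$ there is $h_k\in\cG$ such that
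$f_k(\rho)=h_k(\theta\rho)$ satisfies $f_k\le Tf_k$ on $\Gamma$. Pass to a
subsequence along which $h_k\to h\in\cG$. Then $f_k\to h$ locally uniformly on
$(-1,1)$, with all derivatives. We show that $h\le\ell$ and that $h$ is convex.

Let $e=\max_\Gamma(f_k-\ell)$. Since $\ell$ is affine, for $\rho\in\Gamma$ we have
\[
 f_k(\rho)\le Tf_k(\rho)\le\ell(\theta\rho)+(1-\gamma)e
 \le\ell(\rho)+(1-\theta)+(1-\gamma)e.
\]
Hence $e\le(1-\theta)/\gamma=k^{-2}$, and $h\le\ell$ on $(-1,1)$.

Next fix $\rho\in(-1,1)$, choose $\rho_k\in\Gamma$ tending to $\rho$, and put
$r=\theta\rho_k$. The functions $f_k$ are bounded by one, and their first three
derivatives are uniformly bounded near $\rho$. Their second-order Taylor
expansions at $r$ therefore have error $O(|y-r|^3)$ at every $y\in[-1,1]$,
uniformly for large $k$. The variable $\xi_r$ has mean $r$, variance $(1-r^2)/k$,
and $\E|\xi_r-r|^3=O(k^{-3/2})$. It follows that
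\[
 f_k(\rho_k)\le\E f_k(\xi_r)+2\gamma
 =f_k(r)+\frac{1-r^2}{2k}f_k''(r)+O(k^{-3/2}).
\]
Also $f_k(r)=f_k(\rho_k)+O(k^{-4})$. Multiplying by $k$ and taking the limit gives
$h''(\rho)\ge0$.

Thus $h$ is admissible in~\eqref{eq:alpha}, and
$(1-h(\rho))/2\ge\alpha(1-\rho)/2$. Letting $\rho\to-1$ gives $\alpha^*\ge\alpha$,
a contradiction.
\end{proof}

Fix $k,\nu,\kappa$ from the lemma, and put $J=\lceil16/\kappa\rceil$. Let $d,\tau$
be given by Lemma~\ref{lem:invariance} for $\theta$ and $\epsilon=\kappa/32$.
Choose $\zeta>0$ with $\zeta\le\kappa/64$ and $4d\zeta/\tau^2\le\kappa/32$, and let
$R$ be given by Theorem~\ref{thm:ug}. All these quantities are constants.

\subsection{Available curves}

Let $s\ge64/\kappa$ be an integer size parameter. For $0\le j\le J$, put
\[
 n_j=s^{J+1-j},\qquad N=2n_0,\qquad t_j=N^{3(j+1)}.
\]
We always run the mechanism on the vertex set $[N]$. For a report $w$, let
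$c(w)_{uv}=\E[x_ux_v]$, and let $\cK_j$ be the convex hull of
$\{c(w):\norm w_1\le t_j\}$. Each $\cK_j$ is invariant under permutations of
$[N]$. An edge is cut with probability $(1-c_{uv})/2$, so Lemma~\ref{lem:range}
shows that every distribution $D$ on pairs satisfies
\begin{equation}\label{eq:range}
 \ip{D}{c(\lfloor t_{j+1}D\rfloor)}\le\ip Dc+4/N^3\le\ip Dc+\kappa/16
 \qquad\text{for all }c\in\cK_j.
\end{equation}

A \emph{type} is a string $\sigma\in\{\pm1\}^k$, and two types have correlation
$\varrho(\sigma,\sigma')=\frac1k\sum_i\sigma_i\sigma'_i\in\Gamma$. A function
$f:\Gamma\to[-1,1]$ is \emph{available at level $j$} if, for every assignment of
types $(\sigma_u)_{u\in[n_j]}$, some $c\in\cK_j$ satisfies
\[
 c_{uv}\le f\bigl(\varrho(\sigma_u,\sigma_v)\bigr)
 \qquad\text{for all distinct }u,v\in[n_j].
\]
Let $\cA_j$ be the set of these functions. It is convex, and
$\cA_j\subseteq\cA_{j+1}$.

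\begin{claim}\label{claim:base}
The restriction of $\ell$ to $\Gamma$ belongs to $\cA_0$.
\end{claim}
\begin{proof}
For $i\in[k]$, extend the partition of $[n_0]$ given by the signs $\sigma_{u,i}$
to a balanced partition of $[N]$. Report the complete bipartite graph across it.
By equivariance, all crossing pairs are cut with the same probability, which is
at least $\alpha$. They therefore have correlation at most $1-2\alpha=\ell(-1)$,
and the other pairs have correlation at most $1=\ell(1)$. Thus
$c_{uv}\le\ell(\sigma_{u,i}\sigma_{v,i})$. Average over $i$ and use that $\ell$ is
affine.
\end{proof}

Our potential is $m_j\coloneqq\inf_{f\in\cA_j}\nu(Tf)$. It lies in $[-1,1]$ and is
nonincreasing in $j$. Hence there is a level $j<J$, depending only on $s$, with
\begin{equation}\label{eq:stall}
 m_{j+1}\ge m_j-\kappa/8.
\end{equation}

\subsection{The reduction}

Let $\Omega=(\{\pm1\}^k)^R$. An element $z\in\Omega$ consists of $R$ types
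$z_1,\dots,z_R$, and we also view it as a string of $kR$ signs. Take a unique
game with $|U|\,|\Omega|\le s$. For an edge $e$, define $z^e\in\Omega$ by
$(z^e)_{\pi_e(i)}=z_i$. Fix $j<J$. The set
\[
 W=[n_{j+1}]\times U\times\Omega
\]
has at most $n_j$ elements, and we identify it with a subset of $[n_j]$. For
$\rho\in\Gamma$, let $D_\rho$ be the following distribution on pairs of distinct
elements of $W$.
\begin{enumerate}
\item Choose $v\in V$ with probability proportional to its degree. Choose two
 independent uniform edges $e=(v,u)$ and $e'=(v,u')$ at $v$.
\item Choose a $\theta\rho$-correlated pair $z,z'\in\Omega$, and a uniform pair of
 distinct indices $a,a'\in[n_{j+1}]$.
\item Output the pair formed by $(a,u,z^e)$ and $(a',u',(z')^{e'})$.
\end{enumerate}
Put $D=\sum_\rho\nu(\rho)D_\rho$ and report $\widehat D=\lfloor t_{j+1}D\rfloor$.
This report can be computed in polynomial time. The \emph{response curve} of the
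mechanism is
\[
 f^*(\rho)\coloneqq\ip{D_\rho}{c(\widehat D)},\qquad\text{so that}\qquad
 \nu(f^*)=\ip D{c(\widehat D)}.
\]

\begin{claim}[Completeness]\label{claim:complete}
If the game has value at least $1-\zeta$, then $\nu(f^*)\le m_j+\kappa/8$.
\end{claim}
\begin{proof}
Let $L$ be an optimal labeling, and give the vertex $(a,u,z)$ the type
$z_{L(u)}$. For $f\in\cA_j$, the function $g=(1-\gamma)f+\gamma\ell$ also lies in
$\cA_j$. Let $c\in\cK_j$ witness this for these types, extended arbitrarily to
$[n_j]$.

Both $e$ and $e'$ are satisfied with probability at least $1-2\zeta$. In that
case the two sampled vertices have types $z_{L(v)}$ and $z'_{L(v)}$. The
correlation of these types has the law of $\xi_{\theta\rho}$, independently of
$v,e,e'$. Hence
$\ip{D_\rho}c\le\E g(\xi_{\theta\rho})+4\zeta=Tf(\rho)+4\zeta$. Average over $\nu$,
apply~\eqref{eq:range}, and take the infimum over $f$.
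\end{proof}

The next claim is what allows the argument to be repeated.

\begin{claim}[The response is available]\label{claim:available}
For every game, $f^*\in\cA_{j+1}$.
\end{claim}
\begin{proof}
Let types $(\sigma_a)_{a\in[n_{j+1}]}$ be given. We construct a random injection
$\iota:[n_{j+1}]\to W$. Choose $v$ as in step~1, and a uniform permutation
$\varpi$ of $[n_{j+1}]$. For each of the $kR$ coordinates $l$, choose
independently a uniform index $i_l\in[k]$ and a uniform sign $b_l$. These choices
are shared by all $a$.

Independently for each $a$, choose a uniform edge $e_a=(v,u_a)$ at $v$. Choose also
a string $z(a)\in\Omega$ whose coordinates are independent with means
$\sqrt\theta\,b_l\,\sigma_{a,i_l}$. Set
\[
 \iota(a)=\bigl(\varpi(a),\,u_a,\,z(a)^{e_a}\bigr).
\]
The first coordinate makes $\iota$ injective. For $a\ne a'$, the strings $z(a)$ and
$z(a')$ form a $\theta\rho$-correlated pair with
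$\rho=\varrho(\sigma_a,\sigma_{a'})$. So the pair $\iota(a),\iota(a')$ has law
$D_\rho$, and
\[
 \E_\iota\,c(\widehat D)_{\iota(a)\iota(a')}
 =f^*\bigl(\varrho(\sigma_a,\sigma_{a'})\bigr).
\]
Extend each $\iota$ to a permutation of $[N]$. Since
$\norm{\widehat D}_1\le t_{j+1}$, the left side is an entry of an average of
permuted copies of $c(\widehat D)\in\cK_{j+1}$. This average lies in $\cK_{j+1}$.
\end{proof}

\begin{claim}[Soundness]\label{claim:sound}
If the game has value at most $\zeta$, then $f^*$ is within $\kappa/8$ of
$\cG_\theta$ in the supremum norm.
\end{claim}
\begin{proof}
Since $\cG_\theta$ is convex, it suffices to consider a fixed output $x$. Put
\[
 \psi_u(z)=\E_a\,x_{(a,u,z)},\qquad \psi_v(z)=\E_{e=(v,u)}\,\psi_u(z^e).
\]
If $a,a'$ were independent, the correlation of $x$ under $D_\rho$ would equal
$\E_v\Stab_{\theta\rho}(\psi_v)$. Requiring $a\ne a'$ changes it by at most
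$2/n_{j+1}\le\kappa/16$.

Call $v$ bad if $\Inf^{\le d}_{(i,b)}(\psi_v)>\tau$ for some coordinate
$(i,b)\in[R]\times[k]$. In that case, fix such a coordinate and label $v$ by $i$.
By convexity of influences, at least a $\tau/2$ fraction of the edges $e=(v,u)$ at
$v$ satisfy $\Inf^{\le d}_{(\pi_e(i),b)}(\psi_u)\ge\tau/2$. Each $\psi_u$ has at
most $2d/\tau$ coordinates with influence this large. Label $u$ by the first
component of a uniformly random one of them, if there is any. In expectation, this
labeling satisfies at least a $\Pr[v\text{ is bad}]\,\tau^2/(4d)$ fraction of the
edges. Hence $\Pr[v\text{ is bad}]\le4d\zeta/\tau^2\le\kappa/32$.

For each $v$ that is not bad, Lemma~\ref{lem:invariance} gives $\phi_v$ with
$|\Stab_{\theta\rho}(\psi_v)-S_{\phi_v}(\theta\rho)|\le\kappa/32$ on $\Gamma$. For
bad $v$, take $\phi_v=0$. The function $\rho\mapsto\E_vS_{\phi_v}(\theta\rho)$ lies
in $\cG_\theta$, and the three errors add up to at most $\kappa/8$.
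\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Use a level $j$ that satisfies~\eqref{eq:stall}. If the game has value at most
$\zeta$, then Claim~\ref{claim:sound}, Lemma~\ref{lem:separation}, and the
Lipschitz property of $T$ give $\nu(f^*)\ge\nu(Tf^*)+3\kappa/4$. By
Claim~\ref{claim:available}, $\nu(Tf^*)\ge m_{j+1}$. Therefore
\[
 \nu(f^*)\ge m_j+5\kappa/8.
\]
If the game has value at least $1-\zeta$, then $\nu(f^*)\le m_j+\kappa/8$ by
Claim~\ref{claim:complete}.

Some integer multiple $b$ of $\kappa/8$ lies in $[m_j+\kappa/4,\,m_j+3\kappa/8]$.
Given $(j,b)$, we run the mechanism repeatedly, estimate $\nu(f^*)$ to within
$\kappa/16$, and compare the estimate with $b$. This distinguishes the two cases
with high probability, for every game with $|U|\,|\Omega|\le s$, in expected time
polynomial in $s$ and the size of the game. The pair $(j,b)$ depends only on $s$
and has a constant number of possible values.

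It remains to remove this advice. Given a 3SAT formula, choose a polynomially
large $s$ that is valid for every formula obtained from it by fixing variables.
For each possible $(j,b)$, use the test to search for a satisfying assignment one
variable at a time. Accept only if an assignment is found and verified, and stop
after a sufficiently large polynomial time. We never accept an unsatisfiable
formula, and the correct pair accepts a satisfiable one with probability at least
$1/2$. Hence $\NP=\RP$.
\end{proof}

\section{Boolean predicates}\label{sec:predicates}

We prove Theorem~\ref{thm:dichotomy}. The mechanism cancels the higher odd moments
of a biased rounding, in the spirit of~\cite{Has05,CHIS12}.

\begin{proof}[Proof for Chow-robust predicates]
Here $P(-y)=1-P(y)$. So $\mu=1/2$, and all other nonzero Fourier coefficients have
odd degree. Choose distinct rationals $r_1,\dots,r_q\in(0,1]$. The matrix
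$(r_i^{2j-1})_{i,j\in[q]}$ is nonsingular, so there are rationals $c_i$ for which
$\sum_ic_ir_i^{2j-1}$ equals one when $j=1$ and zero when $2\le j\le q$. Let $\xi$
equal $\sgn(c_i)r_i$ with probability proportional to $|c_i|$. Then $\E\xi>0$, and
the odd moments of $\xi$ of orders between $3$ and $q$ vanish.

For $z\in\{\pm1\}^n$, draw $\xi$ and then draw the $x_u$ independently with means
$\xi z_u$. Any weight vector $w$ has expected value
$\norm w_1/2+(\E\xi)\Lambda_w(z)$, where $\Lambda_w(z)$ is the weighted sum of
$P^{=1}$ over the constraints evaluated at $z$. This is linear in $z$, so we can
maximize the expected welfare over $z$ exactly and charge VCG payments.

Normalize $\norm w_1=1$, and let $a>0$ and $A$ be the minimum and maximum of
$|P^{=1}|$. If the optimum is $c$, then
$\max_z\Lambda_w(z)\ge\max\{0,\,ca-(1-c)A\}$. Put $c_0=(A+a/2)/(A+a)<1$. For
$c\ge c_0$ the ratio is at least $1/2+a\,\E\xi/2$, and for $c<c_0$ it is at least
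$1/(2c_0)$. Both numbers exceed $1/2$.
\end{proof}

For the converse, a \emph{$d$-XOR instance} is a distribution over pairs
$(Q,\sigma)$, where $Q$ is a set of $d$ variables and $\sigma$ is a sign. Put
$\adv(x)=\E[\sigma x^Q]$. We use the following hardness statement: for every
$d\ge2$ and $\epsilon'>0$ there is $a>0$ such that it is NP-hard to distinguish
$\max\adv\ge a$ from $\max\adv\le\epsilon'a/2$. For $d\ge3$, this follows from
H\aa stad's gap $1-\epsilon$ versus $1/2+\epsilon$ for linear
equations~\cite{Has01}. For $d=2$, it follows from Theorem~\ref{thm:ug} and the gap
$1/2+\epsilon$ versus $1/2+O(\epsilon/\log(1/\epsilon))$ for Max-Cut of Khot and
O'Donnell~\cite{KO09}.

\begin{proof}[Proof for all other predicates]
Suppose that an efficient truthful mechanism has ratio $\mu+\epsilon$. We use one
agent and $N$ variables, and symmetrize the mechanism under permutations and
negations of the variables. For a fixed rational distribution $\pi$ on
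$P^{-1}(1)$, let $w_\pi$ be the following instance, scaled to have integer weights:
choose $q$ distinct variables uniformly, and choose the signs $b\sim\pi$. The
all-ones assignment satisfies every constraint. The output on $w_\pi$ is
exchangeable, so $\E x^Q=m_{|Q|}$ for some numbers $m_j$. The ratio guarantee reads
\begin{equation}\label{eq:planted}
 \sum_{S\ne\emptyset}\widehat P(S)\,\E_\pi[b^S]\,m_{|S|}\ge\epsilon.
\end{equation}

We claim that there are $\pi$ and $\epsilon'>0$ with the following property. For
every large $N$, some set $S$ of size $d\ge2$ has $\widehat P(S)\ne0$ and
$|m_d|\ge\epsilon'$, with $m_d>0$ if $d$ is even.

First suppose that $\widehat P(S)\ne0$ for some $S$ of even size $d\ge2$. Take
$\pi$ uniform. By~\eqref{eq:planted}, $|m_j|\ge\epsilon2^{-q}$ for some $j\in[q]$.
If $\bar x$ is the average of the coordinates of $x$, then
$m_i=\E\bar x^i+O(1/N)$ for all $i\le q$. Hence $\E|\bar x|\ge\epsilon2^{-q-1}$ for
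large $N$, and Jensen's inequality gives $m_d\ge(\epsilon2^{-q-1})^d-O(1/N)$.

Otherwise $P(y)+P(-y)=2\mu$ for all $y$, which forces $P(-y)=1-P(y)$. Since $P$ is
not Chow-robust, some $y\in P^{-1}(1)$ has $P^{=1}(y)\le0$. Under the uniform
distribution on $P^{-1}(1)$, the mean of $P^{=1}$ is $\norm{P^{=1}}_2^2/\mu\ge0$.
So some rational mixture $\pi$ has $\E_\pi P^{=1}=0$. The terms with $|S|=1$
in~\eqref{eq:planted} then sum to zero. Some $S$ of odd size $d\ge3$ must therefore
have $\widehat P(S)\ne0$ and $|m_d|\ge\epsilon2^{-q}$. This proves the claim.

Now take a $d$-XOR instance on the first $N-q$ variables. We turn a sample
$(Q,\sigma)$ into a constraint as follows. Place the variables of $Q$ in the
positions $S$, and fill the other positions with distinct variables from among the
last $q$. Choose $b$ uniformly subject to $b^S=\sigma\sgn\widehat P(S)$. All other
nonconstant Fourier terms average to zero, so in the resulting distribution $D$ an
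assignment $x$ has value $\mu+|\widehat P(S)|\adv(x)$.

For each $z\in\{\pm1\}^N$, negating the variables of $w_\pi$ according to $z$ gives
a report whose output satisfies $\E x^Q=m_dz^Q$ whenever $|Q|=d$. These reports
have polynomial total weight. By Lemma~\ref{lem:range}, the output on
$\lfloor tD\rfloor$, for a large enough polynomial $t$, satisfies
\[
 \E\adv(x)\ge\max_zm_d\adv(z)-O(1/N)\ge\epsilon'\max_z\adv(z)-O(1/N).
\]
For odd $d$, the last step uses $\adv(-z)=-\adv(z)$. Estimating $\E\adv(x)$
therefore solves the NP-hard gap problem above. The set $S$ depends only on $N$ and
has a constant number of possible values. Padding the instances to a common $N$ and
trying every $S$, as at the end of Section~\ref{sec:lower}, gives $\NP=\RP$.
\end{proof}

\begin{thebibliography}{KKMO07}\small
\bibitem[CHIS12]{CHIS12} M.~Cheraghchi, J.~H\aa stad, M.~Isaksson, and O.~Svensson.
Approximating linear threshold predicates. \emph{ACM Trans. Comput. Theory}, 2012.
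\bibitem[Dob11]{Dob11} S.~Dobzinski. An impossibility result for truthful
combinatorial auctions with submodular valuations. In \emph{STOC}, 2011.
\bibitem[DoV12]{DoV12} S.~Dobzinski and J.~Vondr\'ak. The computational complexity
of truthfulness in combinatorial auctions. In \emph{EC}, 2012.
\bibitem[DRY11]{DRY11} S.~Dughmi, T.~Roughgarden, and Q.~Yan. From convex
optimization to randomized mechanisms: toward optimal combinatorial auctions.
In \emph{STOC}, 2011.
\bibitem[Dug11]{Dug11} S.~Dughmi. A truthful randomized mechanism for combinatorial
public projects via convex optimization. In \emph{EC}, 2011.
\bibitem[DuV11]{DuV11} S.~Dughmi and J.~Vondr\'ak. Limitations of randomized
mechanisms for combinatorial auctions. In \emph{FOCS}, 2011.
\bibitem[EKK$^+$26]{EKK26} M.~Eli\'a\v s, G.~Kamath, J.~Kulkarni, G.~Z. Li, J.~Liu,
S.~Mahabadi, P.~Peng, J.~Tarnawski, H.~Xu, and Z.~Zou. Polynomial-time
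differentially private synthetic graph release with nearly-linear additive error.
arXiv:2611.06670, 2026.
\bibitem[EKKL20]{EKKL20} M.~Eli\'a\v s, M.~Kapralov, J.~Kulkarni, and Y.~T. Lee.
Differentially private release of synthetic graphs. In \emph{SODA}, 2020.
\bibitem[FL06]{FL06} U.~Feige and M.~Langberg. The RPR$^2$ rounding technique for
semidefinite programs. \emph{J. Algorithms}, 2006.
\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[GW95]{GW95} M.~X. Goemans and D.~P. Williamson. Improved approximation
algorithms for maximum cut and satisfiability problems using semidefinite
programming. \emph{J. ACM}, 1995.
\bibitem[H\aa s01]{Has01} J.~H\aa stad. Some optimal inapproximability results.
\emph{J. ACM}, 2001.
\bibitem[Has05]{Has05} G.~Hast. Beating a random assignment. In \emph{APPROX}, 2005.
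\bibitem[HK12]{HK12} Z.~Huang and S.~Kannan. The exponential mechanism for social
welfare: private, truthful, and nearly optimal. In \emph{FOCS}, 2012.
\bibitem[Kho02]{Kho02} S.~Khot. On the power of unique 2-prover 1-round games.
In \emph{STOC}, 2002.
\bibitem[KKMO07]{KKMO07} S.~Khot, G.~Kindler, E.~Mossel, and R.~O'Donnell. Optimal
inapproximability results for MAX-CUT and other 2-variable CSPs?
\emph{SIAM J. Comput.}, 2007.
\bibitem[KO09]{KO09} S.~Khot and R.~O'Donnell. SDP gaps and UGC-hardness for
Max-Cut-Gain. \emph{Theory of Computing}, 5:83--117, 2009.
\bibitem[Kri77]{Kri77} J.-L. Krivine. Sur la constante de Grothendieck.
\emph{C. R. Acad. Sci. Paris}, 1977.
\bibitem[LLZ02]{LLZ02} M.~Lewin, D.~Livnat, and U.~Zwick. Improved rounding
techniques for the MAX 2-SAT and MAX DI-CUT problems. In \emph{IPCO}, 2002.
\bibitem[LM26]{LM26} C.~Liu and B.~Meng. Tight bounds for differentially private
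cut release. arXiv:2611.19538, 2026.
\bibitem[LS11]{LS11} R.~Lavi and C.~Swamy. Truthful and near-optimal mechanism
design via linear programming. \emph{J. ACM}, 2011.
\bibitem[Mir17]{Mir17} I.~Mironov. R\'enyi differential privacy. In \emph{CSF}, 2017.
\bibitem[MOO10]{MOO10} E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz. Noise
stability of functions with low influences: invariance and optimality.
\emph{Ann. of Math.}, 2010.
\bibitem[NR01]{NR01} N.~Nisan and A.~Ronen. Algorithmic mechanism design.
\emph{Games Econom. Behav.}, 2001.
\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.
\bibitem[Ope26]{OAI26} OpenAI. The Unique Games Theorem. Preprint,
\url{github.com/openai/math}, September 2026.
\bibitem[OW08]{OW08} R.~O'Donnell and Y.~Wu. An optimal SDP algorithm for Max-Cut,
and equally optimal Long Code tests. In \emph{STOC}, 2008.
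\bibitem[PSS08]{PSS08} C.~Papadimitriou, M.~Schapira, and Y.~Singer. On the hardness
of being truthful. In \emph{FOCS}, 2008.
\bibitem[Rag08]{Rag08} P.~Raghavendra. Optimal algorithms and inapproximability
results for every CSP? In \emph{STOC}, 2008.
\end{thebibliography}

\appendix
\section{Implementation}\label{sec:implementation}

Truthfulness is an exact property, so we must sample the law specified by
Algorithm~\ref{alg:main} with no error. As in~\cite{DRY11}, we raise the precision
until the outcome is determined. Below, ``polynomial'' refers to $n$, the encoding
lengths of the reports and of $\lambda$, and the number $b$ of bits of precision.

\paragraph{Evaluating the curve.}
Since $\theta<1$, truncating the series for $f$ or $f'$ after $O(b)$ terms leaves an
error of at most $2^{-b}$ on $[-1,1]$. The dimension $M$ is fixed, so these terms
involve polynomially many Hermite coefficients of the step functions. Each
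coefficient is a fixed linear combination of products of Gaussian integrals of
Hermite polynomials over intervals with rational or infinite endpoints. Such
integrals can be computed to $b$ bits in polynomial time.

\paragraph{Computing the optimizer.}
At $X=X(w)$, the derivative of $\Phi_w$ in direction $I-X$ vanishes. Hence
\[
 \tr X^{-1}\le n+\frac{L_f\norm w_1}{2\lambda}.
\]
Let $K$ be an integer upper bound on the right side, of polynomial encoding length.
We may optimize over the matrices with unit diagonal and $X\succeq I/(2K)$. In the
off-diagonal coordinates, this is a bounded convex body that contains a ball of
radius $1/(2n)$ around $I$. On it, $\Phi_w$ has a Lipschitz constant of polynomial
encoding length. It is also $(\lambda/n^2)$-strongly concave in the Frobenius norm,
because $X\preceq nI$. The ellipsoid method~\cite{GLS88} therefore computes
$\max\Phi_w$ and $X(w)$ to $b$ bits in polynomial time. The same follows for
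$\mathrm{pay}_i$, and for the square root of
$\theta X+(1-\theta)I\succeq(1-\theta)I$.

\paragraph{Exact sampling.}
Represent each of the $nM$ underlying standard Gaussians as the inverse normal
distribution function of a uniform number whose bits are drawn on demand. In round
$b=1,2,\dots$, reveal $O(b+\log n)$ bits of each uniform number and compute
certified intervals for the coordinates $z^j_u$. Unless some uniform number lies
within $2^{-b}$ of $0$ or $1$, these intervals can be made shorter than $2^{-b}$ in
polynomial time. We stop once they determine the grid cell of $\phi_l$ at every
vertex.

Each $z^j_u$ is a standard Gaussian, so it lies within $2^{-b}$ of a breakpoint with
probability $O(2^{-b})$. Round $b$ is thus inconclusive with probability
$O(n2^{-b})$, and the expected total time is polynomial. The remaining choices of
the rounding have rational probabilities and are sampled exactly.

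Finally, an agent with $w^i=0$ pays nothing. Any other agent pays $\norm{w^i}_1$
with probability $\mathrm{pay}_i/\norm{w^i}_1$, and nothing otherwise. By
Lemma~\ref{lem:truthful}, this ratio lies in $[0,1]$. We compare it with a uniform
number by the same procedure.

\end{document}
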